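\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corr}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{convention}[thm]{Convention}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\Aff}{\mathbb A}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fb}{\mathfrak b}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}

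\title{Uniform finiteness and the $j$-function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an irreducible plane curve of degree $D$ which is not horizontal, vertical or modular meets the product of any two isogeny classes of $j$-invariants in at most $c(D)$ points. Such a bound was proved by Freitag and Scanlon for transcendental isogeny classes. For algebraic classes without complex multiplication the intersection was known to be finite, with a bound depending on the classes. In particular, there is an absolute constant $c$ such that, for every non-identity automorphism $\psi$ of the projective line, the isogeny classes of $t$ and of $\psi(t)$ determine the complex number $t$ up to at most $c$ possibilities. This gives a uniform answer to a question of Mazur. The proof rests on a new lower bound for Galois orbits, obtained from the combinatorics of isogeny trees and a study of the Schwarzian equation of the $j$-function near a cusp at a single place.
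\end{abstract}

\maketitle

\section{Introduction}

An isogeny class of complex elliptic curves is a countable dense subset of the $j$-line, and one expects it to respect no algebraic relation other than the modular ones. Write $\Iso(a)$ for the set of $j$-invariants of the curves isogenous to the curve with $j$-invariant $a$. Habegger and Pila~\cite{HP12} and Orr~\cite{Orr} confirmed the expectation qualitatively: an irreducible plane curve $C$ which is not horizontal, vertical or modular contains only finitely many points of $\Iso(a)\times\Iso(b)$. This case of the Andr\'e--Pink--Zannier conjecture has since been extended to all Shimura varieties of abelian type~\cite{RY}.

Mazur, who was looking for compact invariants of elliptic curves, asked how large this finite set can be (see the introduction of~\cite{FS}). The proofs just mentioned give bounds which depend on the arithmetic of $a$ and $b$. A bound depending only on $\deg C$ was known in two extreme cases. If both classes have complex multiplication, it follows from the Andr\'e--Oort theorem~\cite{Pila} and automatic uniformity~\cite{Scanlon}. If both are transcendental, Freitag and Scanlon~\cite{FS} deduced it from the strong minimality of the differential equation of the $j$-function, with explicit constants which Binyamini~\cite{Binyamini} improved. Their method is blind to algebraic numbers, because these are constants for every derivation.

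We prove the uniform statement for all $a$ and $b$. Our Theorem~\ref{main} says that for every $D$ there is a number $c(D)$ such that
\[
\#\bigl(C\cap(\Iso(a)\times\Iso(b))\bigr)\le c(D)
\]
for all $a,b\in\CC$ and all irreducible curves $C$ of degree at most $D$ which are not horizontal, vertical or modular. The bound involves neither the heights and fields of definition of $a$, $b$ and $C$, nor the reduction of the elliptic curves, nor the primes which divide the degrees of the isogenies. It is a modular counterpart of the uniform Mordell--Lang theorem for curves of Dimitrov, Gao and Habegger~\cite{DGH} and K\"uhne~\cite{Kuhne}, with no term playing the role of the rank.

Uniformity of this kind is an unlikely intersection problem in high dimension, as Stoll~\cite{Stoll} explained in the abelian setting. Here $n$ points of $C$ in one product of isogeny classes give a point of $C^n\subseteq Y(1)^{2n}$ on a special subvariety of dimension at most two. Habegger and Pila~\cite{HP16} reduced the Zilber--Pink conjecture for $Y(1)^n$ to a lower bound for Galois orbits. Such bounds have been proved for various classes of curves~\cite{HP12,DO,DOP}, and recently by Papas~\cite{Papas} for all curves in $Y(1)^3$. The results of~\cite{AEF} allow higher dimension but require transcendence assumptions on the variety. None of these covers $C^n$ for an arbitrary curve $C$ over $\Qb$.

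Here is the plan of the proof. Take a large but fixed number of points $(x_i,y_i)$ of the intersection, and let $H$ be the largest degree of a minimal isogeny between their coordinates. Point counting, with the theorem of Freitag and Scanlon as one input, shows that they generate a field of degree $O(H^\epsilon)$. Many other curves isogenous to the $x_i$ are then defined over this small field, namely those obtained by mixing the $x_i$ prime by prime. All of them have large height, and so each is very close to the cusp at some place. We choose one of them which lies near many of the $x_i$ in the product of the Bruhat--Tits trees. At its place those $x_i$ are all large, and of very different sizes. The Schwarzian equation of the $j$-function shows that the corresponding $y_i$ cannot then be isogenous by isogenies of degree at most $H$.

Several ingredients have a history. Playing an isogeny estimate against the behaviour at the cusps is the idea of Bilu and Parent~\cite{BP}. Commutators of reduced isogenies are used in~\cite{DOP,Papas}. Our ramification estimate is a variant of arguments of Serre~\cite{Serre}, and we borrow Plotkin's bound~\cite{Plotkin} from coding theory. We use neither $G$-functions nor equidistribution.

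Section~\ref{basic} collects the facts we need about the $j$-function and isogenies. Section~\ref{counting} bounds the field of definition from above. Section~\ref{local} contains the argument at one place, and in Section~\ref{trees} we find that place. These three sections are independent of one another. In Section~\ref{final} we prove the theorem and apply it to Mazur's question.

\section{Basic theory of the $j$-function and of isogenies}\label{basic}

Let $\fh$ be the upper half-plane and $\cF$ the standard fundamental domain for $\SL_2(\ZZ)$. Write $j(\tau)=J(q)=q^{-1}+744+\cdots$ with $q=e^{2\pi\sqrt{-1}\tau}$. The inverse series $q(x)=x^{-1}+744x^{-2}+\cdots$ has integer coefficients. It converges for large complex $x$, and for $x\in\CC_p$ with $|x|>1$, where it gives the Tate parameter. We normalize $|p|=1/p$. Thus at every place a positive integer $n$ satisfies $1/n\le|n|\le n$.

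For a derivation $'$ put
\[
S(y)=\frac{y'''}{y'}-\frac32\Bigl(\frac{y''}{y'}\Bigr)^2,\qquad
\chi(y)=S(y)+R(y)\,y'^2,\qquad
R(y)=\frac{y^2-1968y+2654208}{2y^2(y-1728)^2}.
\]
The differential equation of $j$ and the chain rule give
\begin{equation}\label{chi}
\chi(j(z))=S(z),\qquad \chi(J(q))=S(\log q).
\end{equation}
The second formula involves only $q'/q$ and its derivatives. It comes from an identity of Laurent series over $\QQ$, so it also holds $p$-adically. By the first, nonconstant functions related by a modular polynomial $\Phi_N$ have the same value of $\chi$.

We use two results from functional transcendence.

\begin{thm}[Pila--Tsimerman~\cite{PT}]\label{AS}
Let $z_1,\dots,z_t$, $t\ge1$, be nonconstant holomorphic germs with values in $\fh$ such that no two of the $j(z_i)$ satisfy a modular equation. Then the $z_i$ and $j(z_i)$ generate a field of transcendence degree at least $t+1$ over $\CC$.
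\end{thm}

\begin{thm}[Freitag--Scanlon~\cite{FS}]\label{FSthm}
In a differentially closed field of characteristic zero, each fibre of $\chi$ is strongly minimal of order three. If generic elements $x$ and $y$ of two fibres, equal or not, are interalgebraic over the base field, then $\Phi_N(x,y)=0$ for some $N$.
\end{thm}

For isogenous $a$ and $b$ let $N(a,b)$ be the least degree of an isogeny between the corresponding curves. Let $h$ be the absolute logarithmic Weil height. If $a$ and $b$ lie in a number field of degree $d$, then
\begin{align}
N(a,b)&\ll d^2\,(h(a)+\log 2d)^2, \label{GR}\\
|h(a)-h(b)|&\ll 1+\log N(a,b), \label{Paz}
\end{align}
with absolute constants, by \cite[Th\'eor\`eme 1.4]{GR} and \cite{Pazuki}. The exponent $2$ of the height in \eqref{GR} will be essential. If $\tau,\tau'\in\cF$ and $N=N(j(\tau),j(\tau'))$, then by \cite[Lemma 5.2]{HP12}
\begin{equation}\label{matrix}
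\tau'=g\tau\quad\text{for some } g\in\GL_2^+(\QQ)\text{ of height }\ll N^{10}.
\end{equation}
Finally, if $a,b\in\CC_p$ are isogenous and $|a|>1$, then $|b|>1$, and Tate's theory gives
\begin{equation}\label{tate}
q(a)^u=q(b)^{u'}\quad\text{for positive integers $u,u'$ with } uu'=N(a,b).
\end{equation}

\begin{defn}
A \emph{$D$-curve} is an irreducible curve in $\Aff^2$ of degree at most $D$ which is not horizontal, vertical or defined by a modular polynomial. A \emph{configuration} is a finite list of points $(x_i,y_i)$ on a $D$-curve such that the $x_i$ are distinct and mutually isogenous, and likewise the $y_i$. Its \emph{level} is the largest of the numbers $N(x_i,x_k)$ and $N(y_i,y_k)$. If the points are algebraic, its \emph{degree} is the degree over $\QQ$ of the field generated by all their coordinates.
\end{defn}

We fix $D$ throughout. Only finitely many modular curves have degree at most $D$. So the $n$-tuples of points on a $D$-curve with distinct first coordinates and distinct second coordinates form a constructible set $W_n\subseteq\Aff^{2n}$ defined over $\QQ$.

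\section{The Pila--Zannier method and fields of definition}\label{counting}

In this section we show that a large configuration has small degree. We begin with the form of the Freitag--Scanlon bound which we need.

\begin{lem}\label{diff}
In a differentially closed field of characteristic zero, let each of $Y$ and $Y'$ be a fibre of $\chi$ or the field of constants, not both the latter. Then a $D$-curve $C$ meets $Y\times Y'$ in $O_D(1)$ points.
\end{lem}

\begin{proof}
Suppose that the intersection is infinite. By strong minimality it contains a point $(x,y)$ with $x$ generic in $Y$ over a field of definition of the data. Then $y$ is interalgebraic with $x$ and generic in $Y'$. Comparing orders, both sets are fibres of $\chi$. By Theorem~\ref{FSthm} the generic point $(x,y)$ of $C$ satisfies a modular equation, which is absurd. So the intersection is finite. Finite sets in a definable family in a differentially closed field have bounded size~\cite{MMP}.
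\end{proof}

\begin{prop}\label{small}
Let $n$ be large in terms of $D$, and let $\epsilon>0$. The degree $d$ and the level $H$ of a configuration of $n$ algebraic points satisfy $d\ll_{D,n,\epsilon}H^\epsilon$.
\end{prop}

\begin{proof}
Let $Z$ be the set of tuples $\bigl((g_i,g_i')_i,(z_i,z_i')_i\bigr)\in\GL_2^+(\RR)^{2n}\times\cF^{2n}$ such that
\[
z_i=g_iz_1,\qquad z_i'=g_i'z_1',\qquad (j(z_i),j(z_i'))_i\in W_n .
\]
It is definable in $\RR_{\mathrm{an},\exp}$ by~\cite{PS}. By \eqref{matrix}, the $d$ conjugates of the configuration give points of $Z$ with distinct $z$-parts and with rational matrices of height $\ll H^{10}$. If the bound fails, the counting theorem in the form \cite[Corollary 7.2]{HP16} gives a real analytic arc in $Z$ along which the matrices are semialgebraic functions of the parameter $s$ and the $z$-part is not constant. We show that no such arc exists.

Pass to a subarc lying over one locally closed piece of $W_n$, and regard all coordinates as holomorphic germs in $s$. Put $x_i=j(z_i)$ and $y_i=j(z_i')$. These germs define a point of $W_n$, so the points $(x_i,y_i)$ lie on a $D$-curve $C$ over the algebraic closure of the field of meromorphic germs. Let $k$ be the algebraic closure of the field generated over $\CC$ by $s$, $z_1$, $z_1'$ and the coefficients of $C$. It contains every $z_i$ and $z_i'$, and its transcendence degree over $\CC$ is at most $b=3+(D+1)(D+2)/2$.

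Divide the nonconstant germs among the $x_i$ and $y_i$ into classes under modular relations, and let $t$ be the number of classes. For each $i$ the germs $x_i$ and $y_i$ are interalgebraic over $k$. If they are transcendental over $k$, they lie in different classes, since $C$ is not modular. Hence every class which is transcendental over $k$ is interalgebraic over $k$ with another class, and all the classes together have transcendence degree at most $t/2$ over $k$. If $t\ge1$, Theorem~\ref{AS} gives $t+1\le b+t/2$. So $t<2b$.

Sort the indices $i$ by the classes of $x_i$ and $y_i$, counting the constants as one more class. By Lemma~\ref{diff}, each pair of classes occurs $O_D(1)$ times, except possibly the pair in which both coordinates are constant. As $n$ is large, more than $D^2$ of the points are constant. By B\'ezout's theorem $C$ is then defined over $\CC$. Moreover, if $z_i$ and $z_i'$ are constant, then $z_1=g_i^{-1}z_i$ and $z_1'=g_i'^{-1}z_i'$ are algebraic over $\CC(s)$, and so are all the $z$'s.

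Some point $(x_i,y_i)$ is not constant. It is then a generic point of $C$, and neither of its coordinates is constant. The field $\CC(z_i,z_i',x_i,y_i)$ has transcendence degree at most $2$. By Theorem~\ref{AS} the curve $C$ is modular, a contradiction.
\end{proof}

\section{Cusps and the Schwarzian}\label{local}

Let $\KK$ be $\CC$ or $\CC_p$. We show that the first coordinates of a configuration cannot approach the cusp at many different rates.

\begin{prop}\label{localprop}
There are $m$ and $\kappa$, depending only on $D$, with the following property. Let $H\ge2$ and $G\ge\kappa\log H$. No configuration of $m$ algebraic points of level at most $H$ satisfies both of the following for some embedding of $\Qb$ in $\KK$.
\begin{enumerate}
\item $\log|x_1|\ge G$, and $\log|x_{i+1}|-\log|x_i|\ge G$ for $i<m$.
\item $q(x_i)^{a_i}=q(x_1)^{b_i}$ for some positive integers $a_i,b_i\le H$.
\end{enumerate}
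\end{prop}

The proof takes up the rest of the section. Suppose that there is such a configuration, on a $D$-curve $C$, with $m$ and $\kappa$ large. Since $m>D^2$, the curve is defined over $\Qb$.

\begin{convention}
In this section implied constants, and constants $c>0$, depend only on $D$. In particular they do not depend on $p$. A number is \emph{tiny} if its absolute value is at most $e^{-cG}$. A list of nonzero numbers is \emph{spread} if the logarithms of their absolute values differ pairwise by at least $cG$. \emph{Many} means a number which tends to infinity with $m$. As $\kappa$ is large, $e^{cG}$ exceeds any fixed power of $H$.
\end{convention}

\subsection{An annulus}
Let $E_\mu$ be the Legendre family $V^2=U(U-1)(U-\mu)$, unless $\KK=\CC_2$, in which case we take the Deuring family $V^2+\mu UV+V=U^3$. The $j$-invariants are
\[
j_\mu=256\,\frac{(\mu^2-\mu+1)^3}{\mu^2(\mu-1)^2}\qquad\text{and}\qquad j_\mu=\frac{\mu^3(\mu^3-24)^3}{\mu^3-27}.
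\]
Let $\Sigma$ be the set of finite poles of $j_\mu$. Away from $\Sigma$ these families are \'etale over the moduli stack of elliptic curves, over $\ZZ[1/2]$ and $\ZZ[1/3]$ respectively~\cite{KM}.

Let $X$ be the smooth projective model of a component of the curve $\{(x,\mu):(x,j_\mu)\in C\}$. It carries functions $x$, $\mu$ and $y=j_\mu$ of bounded degree, and its genus is bounded. Lift the points of the configuration to points $P_i\in X$, and put $\mu_i=\mu(P_i)$. By the chain rule there is a rational function $f$ on $X$ of bounded degree such that
\begin{equation}\label{f}
\chi(y)-\chi(x)=f\cdot(x'/x)^2
\end{equation}
for the derivation with respect to any local coordinate.

We have $f\ne0$. Indeed, work over $\CC$ and write locally $x=j(z)$ and $y=j(w)$. If $f=0$, then \eqref{chi} shows that $w$ has Schwarzian zero with respect to $z$, so it is a M\"obius function of $z$. Then $C$ is modular by Theorem~\ref{AS}.

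For a Laurent series $F=\sum f_kT^k$ let $\|F\|_r$ be $\sum|f_k|r^k$ if $\KK=\CC$, and $\max|f_k|r^k$ otherwise. Put $\theta=T\,d/dT$. Given an annulus containing many $P_i$, to \emph{shrink} it is to pass to the annulus between its two outermost points $P_i$ and to discard those two points.

\begin{lem}\label{annulus}
There is an annulus $\Omega\subseteq X(\KK)$, with analytic coordinate $T$, which contains many of the $P_i$ and has the following properties.
\begin{enumerate}
\item On $\Omega$ we have $q(x)=T^\nu$ with $1\le\nu\ll1$, and $T$ is tiny.
\item Each of $x$, $y$, $f$ and $x\,d\mu/dx$ has the form $\alpha T^s(1+F)$, where $\alpha\ne0$, $s=O(1)$, and $\|F\|_r$ is tiny for every radius $r$ of $\Omega$.
\item The values $T_i=T(P_i)$, together with the two boundary radii, are spread.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Z\subset X$ consist of the zeros and poles of the four functions and the critical points of $x$. Its size is bounded.

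Suppose that $\KK=\CC$. Many of the $|q(x_i)|$ lie in an interval, with endpoints among the $|q(x_i)|$, which contains no value of $|q(x)|$ on $Z$. Over the corresponding annulus the map $q(x)$ is an unramified covering of bounded degree. One component contains many $P_i$, and it is an annulus on which $q(x)=T^\nu$. Let $g$ be one of the four functions. On a disc of radius $1$ in the variable $\log T$, it has no zero and is constant or at most $(\deg g)$-valent. So $|\theta g/g|\le4\deg g$ at the centre \cite[Chapter 5]{Hayman}. The constant term $s$ of $\theta g/g$ is a winding number, hence a bounded integer. After shrinking, Cauchy's estimates make the sum of the other terms tiny. Integration gives (2).

Suppose that $\KK=\CC_p$. By stable reduction for marked curves~\cite{BPR}, we can remove a bounded number of type 2 points from $X^{\mathrm{an}}\smallsetminus Z$ so as to leave open discs and a bounded number of open annuli, possibly with inner radius zero. On each disc $|x|$ is constant, and equal to its value at one of the removed points. The $|x_i|$ are distinct, so many $P_i$ lie in one annulus. A unit on an open annulus has the form $\alpha T^s(1+F)$, where $F$ has no constant term and all its terms have absolute value less than $1$ throughout. For our functions $|s|$ is at most the degree. In particular the $T_i$ are spread, and after shrinking $F$ and $1/x$ are tiny. So $q(x)$ has this form too, with $s\neq0$. Its $|s|$-th root is a new coordinate as in (1).

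In both cases (3) follows from (1) and the hypothesis on the $|x_i|$.
\end{proof}

\begin{lem}\label{integrate}
Let $\Psi=\sum_{k\ne0}\psi_kT^k$ converge on $\Omega$, and let $u$ be $1$ or $3$. Suppose that $\|\theta^u\Psi\|_r\asymp Mr^s$ for all radii $r$ of $\Omega$, where $M>0$ and $s$ is a bounded integer. Then $s\ne0$ and $|\Psi(T_i)|\asymp M|T_i|^s$. In particular the $\Psi(T_i)$ are spread.
\end{lem}

\begin{proof}
Put $r=|T_i|$. The hypothesis at the radii $re^{\pm cG}$ gives $|k^u\psi_k|r^k\ll e^{-c|k-s|G}Mr^s$, where $|k-s|$ is the ordinary absolute value. Dividing by $k^u$ costs at most a power of the size of $k$. So the terms with $k\ne s$ contribute only a tiny multiple of $Mr^s$, both to $\|\theta^u\Psi\|_r$ and to $\|\Psi\|_r$. The term with $k=s$ must therefore be present, and it dominates both.
\end{proof}

Let $w$ be the constant term of the Laurent series of $\mu$ on $\Omega$. We have $\theta\mu=(x\,d\mu/dx)(\theta x/x)$, and $\theta x/x$ is $-\nu$ plus a tiny series. So Lemma~\ref{integrate} applies to $\mu-w$, and the numbers
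\[
r_i=|\mu_i-w|
\]
are spread. Let $\rho$ be the distance from $w$ to $\Sigma$. Either many of the $r_i/\rho$ are tiny or many of the $\rho/r_i$ are. We treat the two cases in turn. At the complex place both will end with the following form of Liouville's inequality.

\begin{lem}\label{liouville}
Let $z\in\CC$. Four rational functions over $\QQ$, of degree at most $3$ and with coefficients of height $H^{O(1)}$, cannot take tiny and spread values at $z$.
\end{lem}

\begin{proof}
Replacing $z$ by $1/z$ we may assume that $|z|\le1$. The zeros and poles of the functions are algebraic numbers of degree at most $3$ and height $H^{O(1)}$, so distinct ones are at least $H^{-O(1)}$ apart. Let $\beta$ be the one nearest to $z$. Up to a factor $H^{O(1)}$, each value has absolute value $|z-\beta|^k$, where $k$ is the order of the function at $\beta$. As the values are tiny, $k\in\{1,2,3\}$. Two of the functions have the same $k$, so the values are not spread.
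\end{proof}

\subsection{The second coordinates cluster}
Suppose that many of the $r_i/\rho$ are tiny. We keep only these indices, ordered so that $r_i$ decreases. Then $|\mu_i-\mu_{i+1}|\asymp r_i$.

First let $\KK=\CC$. On the disc $|\mu-w|<\rho$, a branch of the inverse of the modular function $\lambda$, followed by an element of $\SL_2(\ZZ)$, gives an injective holomorphic function $\tau(\mu)$ with $j(\tau(\mu))=j_\mu$ and $\tau(w)\in\cF$. Its image contains no two points differing by $2$. By Koebe's theorems, $|\tau'(w)|\rho\le4$ and
\[
|\tau(\mu_i)-\tau(\mu_{i+1})|\asymp|\tau'(w)|\,r_i .
\]
These differences are thus tiny and spread. The $\tau(\mu_i)$ lie in a bounded number of translates of $\cF$ adjacent to it. By \eqref{matrix} they are the images of one of them under rational matrices of height $H^{O(1)}$. This contradicts Lemma~\ref{liouville}.

Next let $\KK=\CC_p$ and $\rho\ne1$. Then $w$ lies in the residue disc of a pole of $j_\mu$, finite or infinite. The formulas for $j_\mu$ show that $|y_i|>1$ and that $y_i/y_k-1$ is tiny. Hence $q(y_i)/q(y_k)-1$ is tiny. In \eqref{tate} we must then have $u=u'$, so this quotient is a root of unity of order at most $H$. If it is not $1$, its distance from $1$ is at least $1/H$. So $y_i=y_k$, a contradiction.

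It remains to consider $\KK=\CC_p$ and $\rho=1$. Take three of the indices, renumbered $1,2,3$, and put $E_i=E_{\mu_i}$, $\pi=\mu_1-\mu_2$ and $\pi'=\mu_2-\mu_3$. Both $\pi$ and $\pi'/\pi$ are tiny. The $E_i$ have good reduction. Choose isogenies $\varphi:E_2\to E_1$ and $\psi:E_2\to E_3$ of degree at most $H$, and work over the ring of integers of a finite extension of $\QQ_p$ over which everything is defined.

We use the following fact from deformation theory. Let $\varpi=\mu-\mu'$ be a nonzero element of the maximal ideal, so that $E_\mu=E_{\mu'}$ modulo $\varpi$. Let $\fb$ be an ideal with $\varpi^2\in\fb\subseteq(\varpi)$.
\begin{quote}
$(*)$ If multiplication by $t\in\ZZ$ modulo $\varpi$ lifts to a homomorphism $E_\mu\to E_{\mu'}$ modulo $\fb$, then $t\varpi\in\fb$.
\end{quote}
Indeed, the obstruction to lifting the identity is the Kodaira--Spencer class. As the family is \'etale over the moduli stack, this class is a unit multiple of $\varpi$ in $(\varpi)/\fb$. Composing with multiplication by $t$ on $E_{\mu'}$ multiplies the obstruction by $t$.

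Modulo $\pi'$ the isogeny $\psi$ is an endomorphism $\psi'$ of $E_2$. It is not multiplication by an integer $t$. Otherwise $t^2=\deg\psi\le H$, while $(*)$ with $\fb=(\pi'^2)$ would make $t$ divisible by the tiny number $\pi'$.

Modulo $\pi$ both isogenies become endomorphisms $\varphi_0$ and $\psi_0$ of $E_2$. By rigidity, the endomorphism rings modulo $\pi'$ and modulo $\pi$ embed in that of the special fibre, and $\psi_0\notin\ZZ$. The commutator $\varphi_0\psi_0-\psi_0\varphi_0$ acts as zero on the Lie algebra, which has rank one. So its degree is divisible by $\pi$. This degree is an integer at most $4H^2$, hence it is zero. Thus $\varphi_0$ is an algebraic integer in the quadratic field $\QQ(\psi_0)$, and
\[
k\varphi_0=a+b\psi_0\quad\text{with } a,b\in\ZZ,\quad 1\le k\le4H,
\]
where $k$ is the absolute value of the discriminant of $\ZZ[\psi_0]$. Put $\fb=(\pi',\pi^2)$. Then $a+b\psi'$ is an endomorphism of $E_2$ modulo $\fb$. Composing its dual with $\varphi$, we get a homomorphism $E_2\to E_1$ modulo $\fb$ which lifts multiplication by $k\deg\varphi$. By $(*)$,
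\[
|\pi|/(4H^2)\le\max(|\pi'|,|\pi|^2).
\]
This is false, since $\pi$ and $\pi'/\pi$ are tiny.

\subsection{The second coordinates approach the cusp}
Suppose now that many of the $\rho/r_i$ are tiny. For all but at most one of these indices, $r_i$ or $1/r_i$ is tiny. In the first case $\mu_i$ is at distance $\asymp r_i$ from a point of $\Sigma$, and in the second $|\mu_i|\asymp r_i$. So many of the $1/y_i$ are tiny and spread. By Lemma~\ref{annulus}(2), after passing to a smaller annulus which still contains many $P_i$, we have
\[
q(y)=\alpha T^{\nu'}\exp\Psi,
\]
where $\nu'$ is a bounded nonzero integer and $\Psi$ is a tiny Laurent series without constant term.

Apply \eqref{chi} and \eqref{f} with the derivation $\theta$. Since $q(x)=T^\nu$ we have $\chi(x)=0$, and therefore
\begin{equation}\label{schwarz}
\frac{\theta^3\Psi}{\nu'+\theta\Psi}-\frac32\Bigl(\frac{\theta^2\Psi}{\nu'+\theta\Psi}\Bigr)^2=f\cdot(\theta x/x)^2 .
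\end{equation}
By Lemma~\ref{annulus}(2) the right side has norm $\asymp Mr^s$ for some $M>0$ and some bounded $s$.

After shrinking once more, $\theta\Psi$ is tiny and $\|\theta^2\Psi\|_r^2$ is a tiny multiple of $\|\theta^3\Psi\|_r$. For $\KK=\CC$ the latter holds because $\|\theta^2\Psi\|_r\le\|\theta^3\Psi\|_r$ and both are tiny. For $\KK=\CC_p$, let $\pm k$, $k\ge1$, be the index of a largest term of $\Psi$ at the radius $r$. Then $\|\Psi\|_r\le e^{-ckG}$ and $\|\Psi\|_r\le k^3\|\theta^3\Psi\|_r$, so
\[
\|\theta^2\Psi\|_r^2\le\|\Psi\|_r^2\le k^3e^{-ckG}\|\theta^3\Psi\|_r .
\]
Hence \eqref{schwarz} gives $\|\theta^3\Psi\|_r\asymp Mr^s$. By Lemma~\ref{integrate}, the tiny numbers $\Psi(T_i)$ are spread.

Let $(c_i)$ be a vector of integers, supported on a bounded set of the remaining indices, such that
\begin{equation}\label{ci}
\textstyle\sum c_i=0,\qquad \sum c_ib_i/a_i=0,\qquad \nu a_i\mid c_i .
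\end{equation}
By hypothesis (2) of the proposition, $\prod T_i^{c_i}=1$. Therefore
\begin{equation}\label{product}
\textstyle\prod q(y_i)^{c_i}=\exp\bigl(\sum c_i\Psi(T_i)\bigr).
\end{equation}

Let $\KK=\CC_p$. By \eqref{tate} the $q(y_i)$ also satisfy relations as in (2). On four indices we can therefore find a nonzero vector $(c_i)$ of size $H^{O(1)}$ which satisfies \eqref{ci} and makes the left side of \eqref{product} equal to $1$. Then $\sum c_i\Psi(T_i)=0$. This is impossible, because the $\Psi(T_i)$ are spread.

Let $\KK=\CC$, and write $y_i=j(\tau_i)$ with $\tau_i\in\cF$. On any three indices, \eqref{ci} has a solution of size $H^{O(1)}$ with no zero entry, since the $b_i/a_i$ are distinct. By \eqref{product} there is an integer $c_0$ with
\[
c_0+\sum c_i\tau_i=\frac1{2\pi\sqrt{-1}}\sum c_i\Psi(T_i).
\]
Taking real parts shows that $c_0$ has size $H^{O(1)}$. By \eqref{matrix} the left side is the value at $\tau_1$ of a rational function as in Lemma~\ref{liouville}. Up to a factor $H^{O(1)}$, the right side has the size of the largest of the three $\Psi(T_i)$. Four disjoint triples of indices now contradict Lemma~\ref{liouville}. This completes the proof of Proposition~\ref{localprop}. \qed

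\section{Isogeny trees}\label{trees}

We now look for a place at which Proposition~\ref{localprop} applies. The curve $C$ plays no role in this section.

\subsection{Trees and horofunctions}
Let $\cV\subset\Qb$ be an isogeny class without complex multiplication. Its elements correspond bijectively to the homothety classes of lattices in $\QQ^2$. So we may identify $\cV$ with the restricted product of the vertex sets of the Bruhat--Tits trees $\cT_\ell$, which are $(\ell+1)$-regular. We write $a=(a_\ell)_\ell$. Give the edges of $\cT_\ell$ length $\log\ell$. The sum of the distances in the trees is then
\[
\dist(a,b)=\log N(a,b).
\]
Let $K$ be a number field of degree $d$ which meets $\cV$. Its absolute Galois group acts on each $\cT_\ell$. Call the fixed vertices \emph{rational}. They form a subtree, and $a\in K$ if and only if every $a_\ell$ is rational.

\begin{lem}\label{thick}
Suppose that three rational vertices of $\cT_\ell$ lie $r\ge1$ steps from a vertex $o$, in three different directions. Then every vertex within $r$ steps of $o$ is rational, and $\ell^r\ll d$ with an absolute constant.
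\end{lem}

\begin{proof}
Choose an elliptic curve $E$ over $K$ in the class with $\ell$-component $o$. Three cyclic subgroups of order $\ell^r$ with pairwise trivial intersections are Galois stable. So Galois acts on $E[\ell^r]$ by scalars, which proves the first claim.

The curve has good or split multiplicative reduction over an extension $F$ of a completion of $K$ above $\ell$ with $[F:\QQ_\ell]\ll d$. Let $e$ be the ramification index of $F$. In the ordinary and multiplicative cases, inertia acts on a cyclic subgroup of order $\ell^r$ by the cyclotomic character, and trivially on the quotient. As it acts by scalars, this character is trivial on inertia modulo $\ell^r$. Thus $e\ge\ell^{r-1}(\ell-1)$.

In the supersingular case $E[\ell^r]$ lies in the formal group. The parameters of the points of exact order $\ell^r$ are the zeros of the power series $[\ell^r](T)/[\ell^{r-1}](T)$, whose constant term is $\ell$. So their product has the same valuation as $\ell$. For each of the $\ell^{r-1}(\ell+1)$ cyclic subgroups of order $\ell^r$, the product over its generators lies in the maximal ideal of $F$. Thus $e\ge\ell^{r-1}(\ell+1)$.
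\end{proof}

A \emph{horofunction} is a function $\delta:\cV\to\RR_{>0}$ for which there are ends $\xi_\ell$ of the trees $\cT_\ell$ such that $\delta(a)$ is multiplied by $\ell$ whenever $a_\ell$ moves one step towards $\xi_\ell$. Extend each place $v$ of $K$ to $\Qb$. We attach horofunctions to $v$ as follows.

If $v$ is finite and $|a|_v>1$ for one $a\in\cV$, and hence for all, put $\delta(a)=\log|a|_v=-\log|q(a)|_v$. This is a horofunction: the quotient of a Tate curve by $\mu_\ell$ has parameter $q^\ell$, its other quotients of degree $\ell$ have parameters $q^{1/\ell}$, and isogenies of degree prime to $\ell$ preserve $\mu_\ell$. The other finite places have no horofunction. For $a\in K$ we have
\begin{equation}\label{finite}
(\log2)/d\le\delta(a)\le d\,h(a).
\end{equation}

If $v$ is archimedean, the elements of $\cV$ are represented by lattices $\Lambda$ in a fixed rational plane in $\CC$. Each rational line in this plane gives a horofunction
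\[
\delta(\Lambda)=2\pi\operatorname{covol}(\Lambda)/|\omega|^2,
\]
where $\omega$ generates the intersection of $\Lambda$ with the line. In other words $\delta=2\pi\operatorname{Im}\tau$, where $\tau$ is the period ratio of an oriented basis beginning with $\omega$. For two different horofunctions $\delta,\delta'$ of $v$ we have
\begin{equation}\label{arch}
\delta(a)\delta'(b)\le4\pi^2N(a,b),\qquad\text{and also}\qquad \log^+|a|_v=\max_\delta\delta(a)+O(1).
\end{equation}
If $\delta(a)$ and $\delta(b)$ are large for the same $\delta$, then $\delta(a)=-\log|q(a)|_v$, and \eqref{tate} holds. Indeed, in bases adapted to the line the isogeny has a triangular matrix.

One kind of subset of $\cV$ has to be set aside. A \emph{$k$-flat triangle} consists of three distinct elements whose three values of $N$ are equal and divisible by at most $k$ primes.

For a finite set $A\subset\cV$ let $\cT_\ell(A)$ be the subtree spanned by its $\ell$-components, let $L_\ell(A)$ be the diameter of this subtree, and put $L(A)=\sum_\ell L_\ell(A)$.

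\begin{prop}\label{global}
Let $m\ge2$ and $k=m^2$. There is $\epsilon>0$ such that the following holds for every large enough $n$. Let $(K,\cV,A)$ run through a sequence in which $A\subset\cV\cap K$ has $n$ elements and contains no $k$-flat triangle. Suppose that $L=L(A)\to\infty$ and $\log d=o(L)$. Then, eventually, there are a horofunction $\delta$ attached to a place of $K$ and $m$ elements of $A$ at which the values of $\delta$ are at least $e^{\epsilon L}$ and differ pairwise by at least $e^{\epsilon L}$.
\end{prop}

For the rest of the section we work along such a sequence, and implied constants may depend on $n$. Let $h$ be the height of some element of $A$. Choose a segment $I_\ell\subseteq\cT_\ell(A)$ of length $L_\ell=L_\ell(A)$, and let $t_\ell$ be the largest distance from a vertex of $\cT_\ell(A)$ to $I_\ell$. The projection to $I_\ell$ of a vertex which attains this distance is at least $t_\ell$ from both endpoints. So Lemma~\ref{thick} shows that the ball of radius $t_\ell$ about this projection is rational, and that
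\begin{equation}\label{tl}
t_\ell\le\log d+O(1)=o(L).
\end{equation}
The endpoints of the $I_\ell$ define two elements of $K$ at distance $L$. By \eqref{GR} and \eqref{Paz},
\begin{equation}\label{hlarge}
h\ge e^{L/2-o(L)} .
\end{equation}

\subsection{A place for each vertex}
The height of an element of $\cV\cap K$ is a weighted sum of horofunctions, up to a small error, and it is nearly constant. This forces the ends of the horofunctions to point in all directions.

\begin{lem}\label{owner}
Let $a\in\cV\cap K$ lie within distance $O(L)$ of $A$. For each $\ell$ with $L_\ell>0$, let $B_\ell$ be a set of at most $\min(\ell,n)$ rational neighbours of $a_\ell$. Then there is a horofunction $\delta$ attached to a place $v$ such that, for each of these $\ell$, the ray from $a_\ell$ to $\xi_\ell$ avoids $B_\ell$. Moreover we can arrange that $v$ is finite or $\delta(a)\ge h\,e^{-o(L)}$.
\end{lem}

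\begin{proof}
The primes in question divide the integer $e^L$, so there are $o(L)$ of them. Let $B$ be the set of elements obtained from $a$ by replacing some of the $a_\ell$ by members of $B_\ell$. Then $B\subset K$, $\#B=e^{o(L)}$, and $h(b)=h+O(L)$ for $b\in B$ by \eqref{Paz}.

Let $\Xi$ consist of the horofunctions of the finite places, together with those archimedean horofunctions which exceed $2\pi$ somewhere on $B$. By \eqref{arch} each archimedean place contributes at most $\#B$ of them. Give a horofunction of $v$ the weight $w_\delta=[K_v:\QQ_v]/d$. By \eqref{arch} again,
\begin{equation}\label{harmonic}
\sum_{\delta\in\Xi}w_\delta\,\delta(b)=h+O(e^{o(L)})\qquad(b\in B).
\end{equation}
Put $k_\ell=\#B_\ell$, and consider the linear form on functions of $b_\ell$ given by
\[
\phi\longmapsto\Bigl(1+\frac{k_\ell}{\ell^2-1}\Bigr)\phi(a_\ell)-\frac{\ell}{\ell^2-1}\sum_{b_\ell\in B_\ell}\phi(b_\ell).
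\]
On the $\ell$-th factor of a horofunction it gives the value at $a_\ell$ if the ray to $\xi_\ell$ avoids $B_\ell$, and it gives zero otherwise. On the constant function $1$ it gives $1-k_\ell/(\ell+1)\ge1/(n+1)$.

Apply the product of these forms to \eqref{harmonic}. The absolute values of its coefficients have sum $e^{o(L)}$. In view of \eqref{hlarge} we obtain
\[
{\sum}'\,w_\delta\,\delta(a)\ge h\,e^{-o(L)},
\]
where the sum runs over those $\delta\in\Xi$ whose rays avoid every $B_\ell$. If no finite place occurs in this sum, the weights which occur add up to at most $\#B$, and the claim follows.
\end{proof}

By \eqref{GR}, any two elements of $A$ are at distance at most $2\log h+o(L)$. For some pairs we can save the factor $2$.

\begin{lem}\label{close}
For every $\epsilon>0$ there is $n_1$, independent of $n$, such that eventually any $n_1$ elements of $A$ include two at distance at most $\log h+\epsilon L$.
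\end{lem}

\begin{proof}
Suppose first that $\sum t_\ell\le\epsilon L/8$. Project the $n_1$ elements to the product of the $I_\ell$. Each edge of each $I_\ell$ separates at most $n_1^2/4$ of the pairs. By averaging, some pair is at distance at most
\[
\frac{n_1}{2(n_1-1)}L+2\sum t_\ell .
\]
For large $n_1$ this is at most $\log h+\epsilon L$, by \eqref{hlarge}.

Suppose now that $\sum t_\ell>\epsilon L/8$. We show that $\log h\ge L-o(L)$, so that any pair will do. By \eqref{tl} we can form disjoint sets of primes with $t_\ell>0$, on each of which $\log d<\sum t_\ell\le2\log d+O(1)$, and the number of these sets tends to infinity. So one such set $V$ has $\sum_{\ell\in V}L_\ell=o(L)$.

For $\ell\in V$ let $o_\ell\in I_\ell$ be the centre of a rational ball of radius $t_\ell$. Consider the elements $a$ such that $a_\ell$ lies on the boundary of this ball for $\ell\in V$, and $a_\ell$ is a fixed endpoint of $I_\ell$ for $\ell\notin V$. There are more than $d$ of them, and their mutual distances are $o(L)$. Apply Lemma~\ref{owner} to each, with $B_\ell$ the neighbour in the direction of $o_\ell$ for $\ell\in V$, and in the direction of the other endpoint of $I_\ell$ for $\ell\notin V$.

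Suppose that all the resulting places are archimedean. Then two of the elements, $a$ and $a'$, have the same place. Their horofunctions $\delta$ and $\delta'$ are different, because for $\ell\in V$ the rays from $o_\ell$ to their ends pass through $a_\ell$ and $a_\ell'$ respectively. Now \eqref{arch} gives $h^2\le e^{o(L)}$, contrary to \eqref{hlarge}.

So some $a$ has a finite place. Let $b$ be obtained from $a$ by moving to the other endpoint of $I_\ell$ for each $\ell\notin V$. Then $\delta(a)=\delta(b)e^{L-o(L)}$. By \eqref{finite} and \eqref{Paz}, $h\ge e^{L-o(L)}$.
\end{proof}

\subsection{Separating the distances}
The next lemma is purely combinatorial. A vertex of a finite tree is \emph{extremal} if it has at most one neighbour in that tree.

\begin{lem}\label{separate}
Let $k=m^2$. There is $m_1$, depending only on $m$, such that every $m_1$-element set $A_1\subset\cV$ without $k$-flat triangles has a subset $A_2$ and a set $U$ of at most $k$ primes with the following property. Put $Q=\exp\sum_{\ell\in U}L_\ell(A_1)$. Any element of $\cV$ can be changed, at the primes of $U$ only, into an element $a$ such that
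\begin{enumerate}
\item $a_\ell$ is an extremal vertex of $\cT_\ell(A_2)$ for each $\ell\in U$, and
\item $m$ of the numbers $\dist(a,z)$, $z\in A_2$, differ pairwise by at least $1/(4Q^2)$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with $A_1$ and repeat the following step at most $k$ times. If the current set is not constant at some prime $\ell$ not used before, choose an edge of $\cT_\ell$ which separates it. Record one element from the smaller side, and replace the set by the larger side. Let $U$ be the set of primes used.

Suppose that $k$ steps are made, with recorded elements $z_1,\dots,z_k$. Put $A_2=A_1$. For $\ell\in U$ let $a_\ell$ and $a_\ell'$ be extremal vertices of $\cT_\ell(A_1)$ on opposite sides of the chosen edge. Let $a$ and $a'$ agree with the given element elsewhere. For $i<i'$ the $i$-th edge separates $z_i$ from $z_{i'}$. So the rational numbers $N(a,z_i)/N(a',z_i)$ are distinct, by unique factorization. Their numerators and denominators are at most $Q$, so their logarithms differ pairwise by at least $1/(2Q^2)$.

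If (2) failed for both $a$ and $a'$, the numbers $\dist(a,z_i)$ would be covered by $m-1$ half-open intervals of length $1/(4Q^2)$, and so would the numbers $\dist(a',z_i)$. As $k>(m-1)^2$, two of the $z_i$ would share both intervals. This contradicts the bound just obtained.

Suppose instead that the process stops early. We are left with a set $A'$ of at least $m_1/2^k$ elements which is constant outside $U$. If $a_\ell\in\cT_\ell(A')$ for $\ell\in U$, then for $z\in A'$ the number $N(a,z)$ is a fixed integer times an integer at most $Q$. So (2) holds as soon as $N(a,z)$ takes $m$ values.

Try $A_2=A'$ with any extremal vertices $a_\ell$. If this fails, $N(a,z)$ is constant on a subset $A_2$ containing at least a fraction $1/m$ of $A'$. In each tree this set lies on a sphere, so every component of every element of $A_2$ is extremal in $\cT_\ell(A_2)$. We may therefore take the $U$-components of $a$ from any element of $A_2$. If all these choices fail, each element of $A_2$ has fewer than $m$ distances to the others. For large $m_1$ we can then choose distinct $z_1,\dots,z_{m+1}\in A_2$, one after another, so that for $i<i'$ the distance $\dist(z_i,z_{i'})$ depends only on $i$. Two of $z_1,\dots,z_m$ have the same distance to $z_{m+1}$, and with it they form a $k$-flat triangle. This is a contradiction.
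\end{proof}

\begin{proof}[Proof of Proposition~\ref{global}]
Take $m_1$ from Lemma~\ref{separate}. Put $\epsilon=1/(8m_1)$, and let $\epsilon'>0$ be small in terms of $m$ and $m_1$.

We first find a subset $A_1\subseteq A$ with $m_1$ elements such that
\begin{equation}\label{A1}
L_\ell(A_1)\le\epsilon'L\quad\text{for all }\ell,\qquad \dist(z,z')\le\log h+\epsilon L\quad\text{for all }z,z'\in A_1 .
\end{equation}
Fewer than $1/\epsilon'$ primes have $L_\ell>\epsilon'L$. For each of these, cut $I_\ell$ into at most $2/\epsilon'+1$ pieces of length at most $\epsilon'L/2$. Sort the elements of $A$ by the pieces to which they project. By \eqref{tl} each class satisfies the first condition, and the number of classes is bounded independently of $n$. If $n$ is large, Ramsey's theorem and Lemma~\ref{close} give a set $A_1$ within one class which satisfies the second condition too.

For $a\in\prod_\ell\cT_\ell(A)$, let $M(a)$ be the sum over $\ell$ of the largest distance from $a_\ell$ to a vertex of $\cT_\ell(A)$. Choose $a$ at random, taking $a_\ell$ to be the $\ell$-component of a uniformly random element of $A_1$, independently for each $\ell$. Fix $z\in A_1$. By \eqref{A1} and \eqref{hlarge}, the expectation of $\dist(a,z)$ is at most
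\[
(1-1/m_1)(\log h+\epsilon L)\le\log h+\epsilon L-L/(2m_1)=\log h-3\epsilon L .
\]
The difference $M(a)-\dist(a,z)$ is a sum over $\ell$ of nonnegative terms. The $\ell$-th term is at least $L_\ell/2$ when $a_\ell=z_\ell$. So its expectation is at least $L/(2m_1)=4\epsilon L$.

Both random variables are sums of independent terms, and the $\ell$-th term ranges over an interval of length at most $2L_\ell(A_1)$. Their variances are therefore at most $\sum L_\ell(A_1)^2\le\epsilon'L^2$. Since $\epsilon'$ is small, Chebyshev's inequality gives a choice of $a$ for which all $2m_1$ variables are within $\epsilon L/2$ of their expectations.

Let $A_2$ and $U$ be given by Lemma~\ref{separate}. For each prime $\ell\le m_1$ move $a_\ell$ to an extremal vertex of $\cT_\ell(A_2)$. Then change $a$ at the primes of $U$ as in that lemma. These moves take place within the trees $\cT_\ell(A_1)$. So they change each of our variables by at most $2(k+m_1)\epsilon'L\le\epsilon L/2$. We now have
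\begin{equation}\label{near}
\dist(a,z)\le\min(\log h,\,M(a))-2\epsilon L\qquad(z\in A_2).
\end{equation}

Choose $b\in\prod_\ell\cT_\ell(A)$ with $\dist(a,b)=M(a)$. Let $B_\ell$ be the set of neighbours of $a_\ell$ which lead towards $b_\ell$ or towards the $\ell$-component of an element of $A_2$. For $\ell\le m_1$ it has at most two members, and for $\ell>m_1$ it has at most $m_1+1\le\ell$. So Lemma~\ref{owner} applies. The resulting horofunction satisfies
\[
\delta(z)=\delta(a)\,e^{-\dist(a,z)}\qquad(z\in A_2\cup\{b\}).
\]
If the place is finite, \eqref{finite} applied to $b$ gives $\delta(a)\ge e^{M(a)-o(L)}$. If it is archimedean, $\delta(a)\ge h\,e^{-o(L)}$. In either case \eqref{near} gives $\delta(z)\ge e^{2\epsilon L-o(L)}$ for $z\in A_2$.

Finally, $m$ of the numbers $\log\delta(z)$ differ pairwise by at least $1/(4Q^2)$, and $Q^2\le e^{2k\epsilon'L}\le e^{\epsilon L/2}$. So the corresponding values $\delta(z)$ differ by at least $e^{3\epsilon L/2-o(L)}$.
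\end{proof}

\section{Uniform finiteness results}\label{final}

\begin{thm}\label{main}
For every $D$ there is a number $c(D)$ with the following property. Let $C\subseteq\Aff^2_\CC$ be an irreducible curve of degree at most $D$ which is not horizontal, vertical or modular. Then for all $a,b\in\CC$,
\[
\#\bigl(C\cap(\Iso(a)\times\Iso(b))\bigr)\le c(D).
\]
\end{thm}

\begin{proof}
Suppose not. A horizontal or vertical line meets a $D$-curve in at most $D$ points, so there are arbitrarily large configurations. The points of $W_n$ which satisfy given modular equations form a constructible set over $\QQ$. So there are arbitrarily large configurations of algebraic points.

Take $m$ and $\kappa$ from Proposition~\ref{localprop}, and put $k=m^2$. Fix $n\ge3$ large enough for Propositions~\ref{small} and~\ref{global}. By Ramsey's theorem there are arbitrarily large algebraic configurations in which each of the two coordinates is of one of three types:
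\begin{enumerate}
\item[(i)] its isogeny class has complex multiplication;
\item[(ii)] it is not of type (i), and any three of its values form a $k$-flat triangle;
\item[(iii)] it is not of type (i), and no three of its values form a $k$-flat triangle.
\end{enumerate}
The number of elliptic curves linked to a given one by an isogeny of degree at most $H$ is bounded in terms of $H$. So we can extract a sequence of configurations of exactly $n$ points, with coordinates of these types, whose levels $H$ tend to infinity. Passing to a subsequence and exchanging the coordinates if necessary, we may assume that the level is attained by the first coordinate. Let $K$ be the field generated by the configuration. By Proposition~\ref{small}, its degree satisfies
\begin{equation}\label{logd}
\log d=o(\log H).
\end{equation}

If the first coordinate is of type (i), Siegel's class number bound shows that the discriminants of the $x_i$, and hence their heights, are bounded by a power of $2d$. By \eqref{GR} so is $H$. If it is of type (ii), then three of the $x_i$ form a $k$-flat triangle with common value $N=H$. At each prime $\ell$ they lie the same number $r_\ell$ of steps from a centre, in three different directions if $r_\ell>0$. So $H=\prod\ell^{2r_\ell}\ll d^{2k}$ by Lemma~\ref{thick}. Both conclusions contradict \eqref{logd} once $H$ is large.

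So the first coordinate is eventually of type (iii). Put $A=\{x_1,\dots,x_n\}$. Then $L=L(A)\ge\log H$, and Proposition~\ref{global} applies. It gives a place $v$ and $m$ of the points which, suitably numbered, satisfy condition (1) of Proposition~\ref{localprop} with $G=e^{\epsilon L}/2$. Here we use that $\log|x_i|_v=\delta(x_i)+O(1)$ when $\delta(x_i)$ is large. They satisfy condition (2) by \eqref{tate}, which holds at an archimedean place too because all the points are large for the same horofunction. Eventually $G\ge\kappa L\ge\kappa\log H$. This contradicts Proposition~\ref{localprop}.
\end{proof}

\subsection{Automorphisms of the Riemann sphere}
The graph of a M\"obius transformation other than the identity is a $2$-curve, since $\Phi_N$ has degree at least $3$ in each variable for $N>1$. So the example which Freitag and Scanlon treated for transcendental $t$ has a uniform answer for every $t$.

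\begin{corr}
Let $\psi$ be an automorphism of $\mathbb P^1_\CC$ other than the identity, and let $t\in\CC$ with $\psi(t)\ne\infty$. At most $c(2)$ complex numbers $s$ satisfy both $s\in\Iso(t)$ and $\psi(s)\in\Iso(\psi(t))$.
\end{corr}

The uniformity in $\psi$ has combinatorial content. Applying the theorem to the lines $x+y=u$ and to the hyperbolas $xy=u$ with $u\ne0$, we find that subsets of isogeny classes have almost no additive or multiplicative structure.

\begin{corr}
Let $A$ and $B$ be finite sets of nonzero complex numbers, each contained in an isogeny class. Then the sum set $A+B$ and the product set $AB$ each have at least $\#A\cdot\#B/c(2)$ elements. The length of an arithmetic or geometric progression of distinct terms within an isogeny class is bounded by an absolute constant.
\end{corr}

\subsection{Curves in products of modular curves}
An irreducible curve in $Y(1)^n=\Aff^n$ is weakly special when any two of its nonconstant coordinates satisfy a modular equation.

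\begin{corr}
Let $C\subseteq\Aff^n_\CC$ be an irreducible curve of degree at most $D$ which is not weakly special. For all $a_1,\dots,a_n\in\CC$, the curve $C$ contains at most $D\,c(D)$ points of $\Iso(a_1)\times\dots\times\Iso(a_n)$.
\end{corr}

\begin{proof}
Some projection to two coordinates maps $C$ dominantly to a $D$-curve, with fibres of at most $D$ points.
\end{proof}

\begin{rem}
For transcendental points, the results of~\cite{FS} are explicit and apply to subvarieties of every dimension. We have not made $c(D)$ explicit, and our argument is confined to curves. Section~\ref{trees} makes no reference to the variety, but Section~\ref{local} relies on the fact that on a curve the size of one coordinate controls the position of the other.
\end{rem}

\end{document}
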